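\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,xspace}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vdp}{\textsc{Vertex-Disjoint Paths}\xspace}
\newcommand{\edp}{\textsc{Edge-Disjoint Paths}\xspace}
\newcommand{\mt}{\textsc{Matrix-Tiling}\xspace}
\newcommand{\curve}{\textsc{Curve-Routing}\xspace}
\newcommand{\bit}{\operatorname{bit}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\rev}[1]{\overline{#1}}
\newcommand{\enc}[1]{\langle #1\rangle}
\newcommand{\problem}[3]{\begin{center}\framebox{\begin{minipage}{0.93\textwidth}
\textbf{#1}\\ \emph{\underline{Input}}: #2\\ \emph{\underline{Question}}: #3
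\end{minipage}}\end{center}}

\title{A Tight Lower Bound for \vdp\\ on Undirected Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \vdp problem we receive an $n$-vertex graph with $k$ terminal pairs, and must decide whether the pairs can be joined by paths that share no vertex. On undirected planar graphs it can be solved in $n^{O(k)}$ time by an algorithm of Schrijver (SICOMP '94), and in $2^{O(k^2)}\cdot n^{O(1)}$ time by an algorithm of Lokshtanov et al.\ (STOC '20). W{\l}odarczyk and Zehavi (FOCS '23) asked whether $2^{o(k^2)}\cdot n^{O(1)}$ time is possible. They noted that, under the Exponential Time Hypothesis (ETH), only $2^{o(\sqrt{k})}\cdot n^{O(1)}$ time was excluded.

We answer their question in the negative: under ETH, \vdp on undirected planar graphs has no $2^{o(k^2)}\cdot n^{o(k)}$ time algorithm. This remains true for maximum degree $3$, and for \edp. In our reduction, as in that of Chitnis (CIAC '21) for planar DAGs, a path stores a number as its position among many parallel lanes. We make this encoding work without edge directions when there are $2^{\Theta(k)}$ lanes.

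The lower bound matches both of the algorithms above:
\begin{itemize}
\item \textbf{Implications for FPT algorithms}: The optimal dependence on $k$ for \vdp is $2^{\Theta(k^2)}$ on undirected planar graphs, and on every fixed surface.
\item \textbf{Implications for Schrijver's algorithm}: Its running time $n^{O(k)}$ cannot be improved to $n^{o(k)}$, on either directed or undirected planar graphs.
\end{itemize}
\end{abstract}

\section{Introduction}

Joining prescribed pairs of vertices by disjoint paths is the basic algorithmic task in the theory of graph minors. On undirected graphs it is fixed-parameter tractable (FPT): it can be solved in $f(k)\cdot n^{O(1)}$ time, where $k$ is the number of pairs and $n$ is the number of vertices. Much effort has gone into making $f$ small, above all on planar graphs. This paper determines how small $f$ can be on planar graphs. We first review the known upper and lower bounds.

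\paragraph{Prior work on algorithms for \vdp:}
Robertson and Seymour~\cite{RS} gave the first FPT algorithm for undirected graphs. The dependence on the size of the graph can be made almost linear~\cite{KPS}, and Cavallaro et al.~\cite{CGKTW} recently obtained the running time $2^{2^{\poly(k)}}\cdot n^2$.

More is known for planar graphs. Schrijver's algorithm~\cite{Sch} takes $n^{O(k)}$ time and also handles directed planar graphs, for which Cygan et al.~\cite{CMPP} later gave an FPT algorithm. For undirected planar graphs, Adler et al.~\cite{AKKLST} showed that the treewidth can be reduced to $2^{O(k)}$. Building on this, Lokshtanov et al.~\cite{LMPSZ} reached $2^{O(k^2)}\cdot n^{O(1)}$ time. Cho, Oh and Oh~\cite{COO} made the dependence on $n$ linear. Cho, Oh and Wiederrecht~\cite{COW} extended this to $2^{O(k^2+g^2)}\cdot n$ time on surfaces of Euler genus $g$.

\paragraph{Prior work on lower bounds for undirected planar graphs:}
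The problem is NP-hard on planar graphs~\cite{Lynch}. Finer results are of three kinds:
\begin{itemize}
\item \textbf{Treewidth}: Adler and Krause~\cite{AK} built instances of treewidth $2^{\Omega(k)}$ whose only solution uses every vertex. Baste and Sau~\cite{BS} excluded, under the Exponential Time Hypothesis (ETH), algorithms that are subexponential in the treewidth.
\item \textbf{Kernels}: W{\l}odarczyk and Zehavi~\cite{WZ} proved that there is no kernel of size $\poly(k)$ unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. Theirs is the closest earlier reduction for this problem.
\item \textbf{Dependence on $k$}: The NP-hardness proof excludes only $2^{o(\sqrt k)}\cdot n^{O(1)}$ time under ETH. This is pointed out in~\cite[Section~6]{WZ}, where it is asked whether $2^{o(k^2)}\cdot n^{O(1)}$ time, or even $2^{O(k)}\cdot n^{O(1)}$ time, can be achieved.
\end{itemize}
Table~\ref{tab} compares the known algorithms with our lower bound.

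\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Graph class} & \textbf{Algorithms} & \textbf{Excluded under ETH}\\ \hline\hline
Undirected planar & $n^{O(k)}$~\cite{Sch}, \ $2^{O(k^2)}n$~\cite{LMPSZ,COO} & $2^{o(k^2)}n^{o(k)}$ \textbf{[this paper]}\\ \hline
Undirected, fixed surface & $2^{O(k^2)}n$~\cite{COW} & $2^{o(k^2)}n^{o(k)}$ \textbf{[this paper]}\\ \hline
Directed planar & $n^{O(k)}$~\cite{Sch}, \ $2^{2^{O(k^2)}}n^{O(1)}$~\cite{CMPP} & $2^{o(k^2)}n^{o(k)}$ \textbf{[this paper]}\\ \hline
\end{tabular}
\caption{Running times for \vdp on embedded graphs.\label{tab}}
\end{table}

\paragraph{Our result:}
We show that the exponent $k^2$ is necessary for the following problem.

\problem{\vdp}{An undirected graph $G$ on $n$ vertices, and pairs $(s_1,t_1),\dots,(s_k,t_k)$ of its vertices.}{Can we choose an $s_i$--$t_i$ path for every $i$ so that no two of the paths share a vertex?}

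\noindent In \edp the paths may share vertices but not edges. ETH is the assumption that 3-SAT on $\nu$ variables needs $2^{\Omega(\nu)}$ time~\cite{IPZ}.

\begin{theorem}\label{thm:main}
Under ETH, neither \vdp nor \edp can be solved in $2^{o(k^2)}\cdot n^{o(k)}$ time on undirected planar graphs of maximum degree~$3$. In particular, neither can be solved in $2^{o(k^2)}\cdot n^{O(1)}$ time.
\end{theorem}

The proof encodes numbers in a similar way to Chitnis's lower bound for \edp on planar DAGs~\cite{Chi}, which is a reduction from \textsc{Grid-Tiling-}$\leq$~\cite{MS}. There, each row and each column of the tiling is represented by a single path, and its value is the position of that path among $N$ parallel lanes. The constraints are tested through crossings that planarity makes unavoidable. So $O(k)$ paths carry $k\log N$ bits, which gives a lower bound of $N^{\Omega(k)}$. For an FPT problem we cannot expect this for all $N$. We obtain it for $N=2^{\Theta(k)}$, where it reads $2^{\Omega(k^2)}$.

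Two features of~\cite{Chi} are unavailable in our setting. First, edge directions are what make the stored values obey inequalities there. We instead fill \emph{every} lane, using $O(\log N)$ long paths, and obtain inequalities by limiting how often a curve may be crossed. Second, row paths cross column paths there, which vertex-disjoint paths cannot do. We therefore lay all of them in parallel and test the tiling constraints by arithmetic on their positions. Three constructions make this possible with $O(k)$ pairs in total:
\begin{enumerate}
\item one path can be forced to occupy the lanes $\pm\delta_0\pm\dots\pm\delta_{d-1}$, for numbers $\delta_j$ that the solution chooses (Lemma~\ref{lem:marker});
\item a spiral with $O(1)$ terminals imposes an arbitrary increasing convex inequality (Lemma~\ref{lem:spiral} and Claim~\ref{clm:tests});
\item $O(k)$ constraints of these two types can transpose a $k\times k$ bit matrix (Lemma~\ref{lem:transpose}) and test its rows and columns against arbitrary lists.
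\end{enumerate}

Several other ingredients are borrowed. Our operation \textsf{Fold} is the doubling step of Adler and Krause~\cite{AK}. W{\l}odarczyk and Zehavi~\cite{WZ} already used such doubling to represent exponentially large numbers in a reduction. They also worked with a capacitated non-crossing problem, and with a quadratic function of the encoded bits. The splitting operation in our last step is the one used in~\cite{Chi,CFS}. Identity~\eqref{eq:swap} below is a form of the standard decomposition of the quantum swap gate into three controlled gates~\cite{NC}.

\paragraph{Placing Theorem~\ref{thm:main} in the context of prior work:}
Assuming ETH, the theorem settles the question of~\cite{WZ}. The algorithms of~\cite{LMPSZ,COO}, and that of~\cite{COW} on any fixed surface, have the optimal dependence on $k$ up to the constant in the exponent. Replacing each edge by two opposite arcs carries the vertex-disjoint bound over to directed planar graphs. Hence the running time of~\cite{Sch} cannot be lowered to $n^{o(k)}$, with or without directions. The theorem also separates our problem from its variant in which every path must be a shortest path, since that variant takes only $2^{O(k\log k)}\cdot n^{O(1)}$ time on planar graphs~\cite{PSW}.

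\paragraph{Organization of the paper:}
Section~\ref{sec:construction} builds an instance of an intermediate problem about curves. Sections~\ref{sec:sound} and~\ref{sec:complete} prove the two directions of its correctness. Section~\ref{sec:proof} turns curves into paths and proves Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} lists open questions.

\paragraph{Notation:}
Intervals consist of integers unless stated otherwise. We write $\bit_j(x)$ for the coefficient of $2^j$ in the binary expansion of $x\ge 0$, and $t_+$ for $\max(t,0)$. The reverse of a word $W$ is $\rev W$. Plane graphs are drawn on the oriented sphere and may have parallel edges. All curves are piecewise linear. A connected plane graph is determined up to homeomorphism by its \emph{rotation system}, i.e., the cyclic orders of the edges around its vertices.

\section{Lower bound for \vdp on undirected planar graphs}

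We reduce from a tiling problem in which each of $h$ rows and $h$ columns chooses an $h$-bit number, and each cell compares one bit.

\problem{\mt}{An integer $h\geq 4$ that is a power of $4$, and sets $\mathcal R_i,\mathcal C_i\subseteq[0,2^h)$ for $0\le i<h$.}{Are there $x_i\in\mathcal R_i$ and $y_j\in\mathcal C_j$ with $\bit_j(x_i)=\bit_i(y_j)$ for all $0\le i,j<h$?}

By the Sparsification Lemma~\cite{IPZ}, ETH excludes $2^{o(\mu)}$ time for 3-SAT with $\mu$ clauses. Replace each variable by one copy per occurrence, and tie the copies together by a cycle of implications. It follows that ETH excludes $2^{o(\nu)}$ time for \emph{sparse formulas}: these have $\nu$ variables, at most three variables in each clause, and at most three clauses containing each variable. The next lemma uses the standard technique of grouping variables and clauses (cf.~\cite{LMS}).

\begin{lemma}\label{lem:sat}
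A sparse formula can be turned in $2^{O(\sqrt\nu)}$ time into an equivalent instance of \mt with $h=O(\sqrt\nu)$.
\end{lemma}
\begin{proof}
Each variable shares a clause with at most six others. So we can greedily partition the variables into seven classes, none of which contains two variables of one clause. Cut the classes into at most $\sqrt\nu+7$ \emph{groups} of size at most $\lceil\sqrt\nu\rceil$. Two clauses \emph{conflict} if they both meet some group. A clause conflicts with at most $9\lceil\sqrt\nu\rceil$ others, so we can partition the clauses into $9\lceil\sqrt\nu\rceil+1$ conflict-free \emph{batches}.

Take one row per group and one column per batch, and pad to an $h\times h$ matrix. Assign an occurrence of a variable in a clause to the cell given by the variable's group and the clause's batch. Distinct occurrences get distinct cells. Let $\mathcal R_i$ consist of the $0/1$ fillings of row $i$ in which all occurrences of the same variable agree. Let $\mathcal C_j$ consist of the fillings of column $j$ that satisfy all clauses in batch $j$. A tiling exists exactly when the formula is satisfiable.
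\end{proof}

\subsection{Construction of the instance $H$ of \curve}\label{sec:construction}

Fix an instance of \mt. In Section~\ref{sec:arith} we rewrite it as a system $\A$ of $O(h)$ constraints on $O(h)$-bit integers. Sections~\ref{sec:corridors}--\ref{sec:spiral} define \curve and develop its gadgets. Section~\ref{sec:assemble} uses them to encode $\A$.

\subsubsection{Construction of the arithmetic system $\A$}\label{sec:arith}

\begin{definition}\textbf{(arithmetic systems)}
An \emph{arithmetic system} has integer \emph{variables}, each confined to a given non-empty finite interval. It also has integer \emph{generators} $\delta_j\in[\delta_j^-,\delta_j^+]$ for $0\le j<d$, where the given bounds satisfy $\delta_j^+\geq\delta_j^->\sum_{i<j}\delta_i^+$. Put $Q(\delta)=\{\sum_j\varepsilon_j\delta_j:\varepsilon\in\{-1,1\}^d\}$. There are two types of constraints:
\begin{itemize}
\item[(S)] $x\in Q(\delta)$, for a variable $x$;
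\item[(C)] $v_3-v_2\ge 2\varphi(v_4-v_1)$, for variables $v_1,\dots,v_4$ that need not be distinct. Here $\varphi$ is an integer-valued, strictly increasing, convex function, given as a table on the interval of possible values of $v_4-v_1$.
\end{itemize}
A \emph{solution} assigns values to the variables and generators so that all constraints hold. The \emph{size} is the total number of variables, generators and constraints. The \emph{magnitude} is the largest absolute value among $1$, the sum $\sum_j\delta^+_j$, the endpoints of the intervals, and the arguments and values of the tables.
\end{definition}

To \emph{express} a condition means to add auxiliary variables and constraints that can be satisfied exactly when the condition holds. The \emph{cost} is the increase in size. Every quantity in this subsection has absolute value $2^{O(h)}$. An auxiliary variable whose interval is not specified gets an interval of this order that contains all its intended values. A constant is a variable with a one-element interval.

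\begin{lemma}\label{lem:linear}
Using only (C), we can express $z\ge\varphi(x)$ at cost $O(1)$ for any table $\varphi$ as above. We can also express a linear equation with $r$ terms and integer coefficients of absolute value $2^{O(h)}$ at cost $O(r)$.
\end{lemma}
\begin{proof}
With $\varphi$ the identity, the constraints $v_3-v_2\ge2(v_4-v_1)$ and $v_2-v_3\ge2(v_1-v_4)$ give an equation. Thus $x+y=z$ is expressed by $t-0=2(z-x)$ and $t-0=2(y-0)$. Next, $z\ge\varphi(x)$ is expressed by $z'=z+z$ and $z'-0\ge2\varphi(x-0)$. For a constant $c\ge1$, the equation $z=cx$ is expressed by $z\ge cx$ and $\bar z\ge c\bar x$, where $x+\bar x=z+\bar z=0$. Every linear equation can be composed from these.
\end{proof}

For a list $g=(g_0,\dots,g_{r-1})$ of variables and a variable $x\in[0,2^r)$, define
\[ x*g=\sum_{j<r}\bit_j(x)\,g_j .\]
A \emph{selection system} has variables, constraints (C), some lists of variables, and constraints of the form $y=x*g$ where $g$ is one of the lists. Its size is the number of variables and constraints plus the total length of the lists. So a list is paid for once, and each use of it costs $O(1)$.

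\begin{lemma}\label{lem:select}
A selection system of size $O(h)$ and magnitude $2^{O(h)}$ can be expressed by an arithmetic system of size $O(h)$ and magnitude $2^{O(h)}$.
\end{lemma}
\begin{proof}
Concatenate the lists into one list $g$ of length $d=O(h)$. Selecting with $x$ from the sublist that starts at index $i$ is the same as selecting with $2^ix$ from $g$. So we may assume that $g$ is the only list.

Let $Y\ge1$ bound all possible $|g_j|$, and put $\Lambda=4dY$. Take generators $\delta_j=\Lambda2^j+\gamma_j$ with $\gamma_j\in[-Y,Y]$. This is allowed because $\delta_j^--\sum_{i<j}\delta_i^+=\Lambda-(j+1)Y>0$. Add a variable $w\in Q(\delta)$ with upper bound $-\Lambda(2^d-1)+dY$. Every signed sum that contains a plus sign exceeds this bound, so $w=-\sum_j\delta_j$.

For a constraint $y=x*g$, take a fresh variable $w'$ and impose instead
\begin{equation}\label{eq:select}
w'\in Q(\delta),\qquad w'-w=2\Lambda x+2y,\qquad |y|\le dY .
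\end{equation}
The first two conditions say that $\Lambda x+y=\Lambda\sum_jb_j2^j+\sum_jb_j\gamma_j$ for some $b\in\{0,1\}^d$. Since $\Lambda>2dY$, the conditions~\eqref{eq:select} express $y=x*\gamma$. Finally, impose~\eqref{eq:select} for $(x,y)=(2^j,g_j)$, for each $j$. This expresses $\gamma=g$.
\end{proof}

\begin{lemma}\label{lem:transpose}
For variables $x_0,\dots,x_{h-1},y_0,\dots,y_{h-1}\in[0,2^h)$, a selection system can express at cost $O(h)$ that $\bit_j(x_i)=\bit_i(y_j)$ for all $i,j$.
\end{lemma}
\begin{proof}
We use two tools on numbers with $O(h)$ bits.
\begin{itemize}
\item A fixed affine function of the bits, with integer coefficients, needs one list of $O(h)$ constants. Each evaluation then costs $O(1)$. We will use only $O(1)$ such functions.
\item One of them is $\psi(x)=\sum_j\bit_j(x)4^j$. The bitwise AND $z=x\wedge\mu$ is expressed by $\psi(x)+\psi(\mu)=2\psi(z)+\psi(z')$ with a fresh $z'$, because neither side has a carry in base $4$. So an AND costs $O(1)$.
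\end{itemize}

\emph{Transposing one block.} Put $L=\sqrt h$, a power of two. We first transpose an $L\times L$ matrix $M$ with entries in $[0,2^L)$. View its indices as vectors over $\mathbb F_2$, and let $F_{ij}=(-1)^{i\cdot j}$ be the Hadamard matrix, so that $F^2=L\cdot I$. With $\circ$ denoting the entrywise product, put $\Phi(M)=F(F\circ M)F$. Then
\begin{align*}
\Phi^2(M)_{pq}&=\sum_{i,j}(-1)^{i\cdot j}M_{ij}\sum_{a,b}(-1)^{a\cdot(p+i)+a\cdot b+b\cdot(q+j)}\\
&=L\sum_{i,j}(-1)^{i\cdot j+(p+i)\cdot(q+j)}M_{ij}=L\,F_{pq}\,(FM^{\mathsf T}F)_{pq}.
\end{align*}
Hence $F\circ\Phi^2(M)=L\cdot FM^{\mathsf T}F$, and therefore
\begin{equation}\label{eq:swap}
\Phi^3(M)=L^3M^{\mathsf T}.
\end{equation}

Put $B=8L$. All entries that arise while computing $\Phi^3(M)$ have absolute value below $L^62^L\le2^{B-1}$. Store a row $w$ of such a matrix in one variable $\enc w=\sum_jw_j2^{Bj}$, and put $\omega=\sum_{j<L}2^{B-1}2^{Bj}$. Then $\enc w+\omega$ is an $8h$-bit number whose $j$-th field of $B$ bits holds $w_j+2^{B-1}$. Each of the three steps of $\Phi$ now costs $O(L)$:
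\begin{itemize}
\item \emph{Multiplying by $F$ on the right.} The number $\enc{wF}$ is a fixed affine function of the bits of $\enc w+\omega$.
\item \emph{Multiplying by $F$ on the left.} Declare the $L$ stored rows as a list $g$. Row $a$ of the product is stored as $2(\mu*g)-(2^L-1)*g$, where the constant $\mu$ has ones exactly at the indices $i$ with $F_{ai}=1$.
\item \emph{Multiplying by $F$ entrywise.} Let $w$ be row $i$, and let the constant $\mu$ have ones exactly in the fields $j$ with $F_{ij}=1$. The new row is stored as $2\big(((\enc w+\omega)\wedge\mu)-(\omega\wedge\mu)\big)-\enc w$.
\end{itemize}
An $h$-bit number is a row $w$ of $L$ digits in base $2^L$, and $\enc w$ is a fixed linear function of its bits. So $L$ such numbers form a matrix $M$, and $L$ others form a matrix $M'$. By~\eqref{eq:swap}, we can express $M'=M^{\mathsf T}$ at cost $O(L)$, by equating the stored rows of $\Phi^3(M)$ with $L^3$ times those of $M'$.

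\emph{Transposing all bits.} Given $h$ numbers of $h$ bits, address bit $j_1L+j_2$ of number $i_1L+i_2$ by $(i_1,i_2,j_1,j_2)\in[0,L)^4$. Exchanging the first two coordinates just renames the numbers. Exchanging the last two applies one fixed permutation of bits to each number, at total cost $O(h)$. Exchanging the middle two transposes $L$ blocks, at total cost $O(L^2)=O(h)$. We exchange the middle pair, then the first pair and the last pair, then the middle pair again. This sends $(i_1,i_2,j_1,j_2)$ to $(j_1,j_2,i_1,i_2)$, as required.
\end{proof}

For $S\subseteq[0,2^h)$, define a table on $[0,2^h)$ by
\[
\varphi_S(x)=\begin{cases}x^2+x&\text{if }x\in S,\\ x^2+x+1&\text{otherwise.}\end{cases}
\]
The first and second differences of $x^2+x$ are at least $2$, so $\varphi_S$ is strictly increasing and convex.

\begin{definition}\textbf{(the system $\A$)}\label{def:A}
Take lists $x=(x_0,\dots,x_{h-1})$ and $y=(y_0,\dots,y_{h-1})$ of variables in $[0,2^h)$, and further variables $z_i,z'_j$. Impose:
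\begin{enumerate}
\item[(A1)] $\bit_j(x_i)=\bit_i(y_j)$ for all $i,j$;
\item[(A2)] $z_i\ge\varphi_{\mathcal R_i}(x_i)$ for all $i$, and $z'_j\ge\varphi_{\mathcal C_j}(y_j)$ for all $j$;
\item[(A3)] $\sum_iz_i=\sum_j2^j(y_j*x)+\sum_ix_i$ \ and \ $\sum_jz'_j=\sum_i2^i(x_i*y)+\sum_jy_j$.
\end{enumerate}
Let $\A$ be the arithmetic system that expresses these conditions by Lemmas~\ref{lem:linear}--\ref{lem:transpose}. It has size $s=O(h)$ and magnitude $X=2^{O(h)}$, and it can be written down in $2^{O(h)}$ time.
\end{definition}

Under (A1) we have $\sum_j2^j(y_j*x)=\sum_ix_i\sum_j2^j\bit_j(x_i)=\sum_ix_i^2$, and symmetrically for $y$. So under (A1), condition (A3) is equivalent to
\begin{equation}\label{eq:squares}
\sum_iz_i=\sum_i(x_i^2+x_i)\qquad\text{and}\qquad\sum_jz'_j=\sum_j(y_j^2+y_j).
\end{equation}

\subsubsection{Curves and corridors}\label{sec:corridors}

It is convenient to describe the cuts of the final graph rather than the graph itself. In the following problem, each edge stands for a cut of bounded capacity.

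\problem{\curve}{A connected plane graph with an integer \emph{budget} $c(e)\ge0$ on each edge. Some vertices, called \emph{pins}, are coloured, and every colour appears on at least two pins.}{Is there a \emph{routing}? A routing consists of pairwise disjoint simple curves, one for each colour. Each curve starts and ends at pins of its colour, visits all pins of its colour in any order, and avoids all other vertices. The interior of each edge $e$ meets the curves in at most $c(e)$ points in total, all of them proper crossings.}

Let $e=uv$ be an edge with uncoloured ends and budget $N\geq1$. We call $e$ \emph{saturated} if every routing crosses it exactly $N$ times. The colours of these crossings, read from $u$ to $v$, form a word. The \emph{language} of $e$ is the set of words obtained from all routings.

\begin{definition}\textbf{(corridors and drawings)}
To \emph{open a corridor} along a saturated edge $e$, add a parallel edge $e'$ of budget $N$ just to the right of $e$. Let $D$ be the disc between them. A \emph{gadget} consists of further vertices and budgeted edges inside $D$. It is attached to the old graph only at $u$ and $v$, and it keeps the graph connected. Its pins may have old or new colours.

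Picture $D$ as a rectangle with left side $e$ and right side $e'$, whose bottom side is collapsed to $u$ and whose top side is collapsed to $v$. Draw $N$ horizontal \emph{strands} across it at heights $1,\dots,N$, coloured by a word $W$. They divide $D$ into \emph{lanes} $0,\dots,N$, numbered from the bottom.

A \emph{drawing over $W$} is a drawing of the gadget in this rectangle, with its given rotation system, together with curves for the new colours. We require that each pin of an old colour lies on a strand of that colour, and that no other vertex lies on a strand. The new curves must obey the rules of a routing and avoid the strands. The strands and new curves together must respect the budgets of the gadget.
\end{definition}

\begin{lemma}\label{lem:corridor}
Open a corridor along a saturated edge with language $\Lang$, and add a gadget. Up to homeomorphism, the restrictions to $D$ of the routings of the new instance are exactly the drawings over the words of $\Lang$.
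\end{lemma}
\begin{proof}
Take a routing of the new instance. Delete the curves of new colours, and trim every other curve to its first and last old pin. This is a routing of the old instance, so it crosses $e$ exactly $N$ times and spells a word of $\Lang$. It meets $D$ in arcs with ends on $e\cup e'$.

Suppose that some arc has both ends on $e$, and take an innermost one. Pushing it across $e$ gives a routing of the old instance with $N-2$ crossings on $e$, which is impossible. Hence $N$ arcs run from $e$ to $e'$, and a homeomorphism of $D$ makes them horizontal. They use up the budgets of both $e$ and $e'$. So nothing else enters or leaves $D$. In particular, nothing was trimmed, and the new curves lie inside $D$.

Conversely, take a drawing over $W\in\Lang$ and a routing of the old instance that spells $W$. Draw $e'$ so close to $e$ that the routing crosses $D$ in $N$ parallel arcs, and paste the drawing into $D$. The result is a routing of a connected plane graph with the rotation system of the new instance.
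\end{proof}

In any drawing, an edge must cross every strand that separates two of its points. Each new curve stays within one lane, since it avoids the strands.

\subsubsection{Placing a marker on all signed sums}

We define three gadgets. Each is placed in a corridor along a saturated edge $uv$ with budget $N$ and language $\Lang$. Each contains an edge $e^*$, along which the next corridor will be opened.
\begin{itemize}
\item $\textsf{Insert}(l,r)$, for $0\le l\le r\le N$. Add an edge $e^*$ from $u$ to $v$ of budget $N+1$. Add pins $y,z$ of a new colour $\kappa$ on opposite sides of $e^*$. Add an edge $uy$ of budget $r$ and an edge $zv$ of budget $N-l$.
\item \textsf{Fold}. Add an uncoloured vertex $u'$ and two edges from $u$ to $u'$: one of budget $0$, and $e^*$ of budget $2N+1$. Add pins $y,z$ of a new colour $\kappa$, with $y$ inside the cycle formed by these two edges and $z$ outside it. Add an edge $uy$ of budget $N$ and an edge $zv$ of budget $0$.
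\item $\textsf{Cut}(\kappa)$, for an old colour $\kappa$. Here we require that $N=4M+3$, and that in every word of $\Lang$ the colour $\kappa$ occurs exactly at the positions
\[ i,\qquad 2M+2-i,\qquad 2M+2+i,\qquad 4M+4-i \]
for some $i\in[1,M]$ depending on the word. Add a path $u,y,y',z',z,v$ with budgets $M,\,0,\,2M+1,\,0,\,2M$. The vertices $y,z$ are pins of colour $\kappa$, the vertices $y',z'$ are uncoloured, and $e^*=y'z'$.
\end{itemize}

\begin{lemma}\label{lem:ops}
In all three cases $e^*$ is saturated. Its language is as follows:
\begin{itemize}
\item after $\textsf{Insert}(l,r)$, the words $A\kappa B$ with $AB\in\Lang$ and $l\le|A|\le r$;
\item after \textsf{Fold}, the words $W\kappa\rev W$ with $W\in\Lang$;
\item after $\textsf{Cut}(\kappa)$, the factors of the words of $\Lang$ that lie strictly between the first and third occurrence of $\kappa$.
\end{itemize}
\end{lemma}
\begin{proof}
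By Lemma~\ref{lem:corridor} it suffices to consider drawings over a word $W\in\Lang$.

\textsf{Insert}. Let the new curve lie in lane $i$. The edges $uy$ and $zv$ force $l\le i\le r$. The edge $e^*$ crosses all $N$ strands. It also crosses the new curve, since it separates $y$ from $z$. Its budget allows no other crossing, so it spells $W$ with $\kappa$ inserted after position $i$. Each $i\in[l,r]$ is attained by drawing the three edges vertically and the new curve horizontally.

\textsf{Fold}. The edges of budget $0$ put $u'$ in lane $0$ and $z$ in lane $N$. So the new curve lies in lane $N$, and it must cross $e^*$ to reach $y$. Thus $e^*$ goes from lane $0$ to lane $N$, crosses the new curve, and returns to lane $0$. This takes all $2N+1$ crossings and spells $W\kappa\rev W$. For a drawing, put $y$ below $z$ in lane $N$, and let $e^*$ go straight up, over $y$, and straight down.

\textsf{Cut}. The edge $uy$ forces $y$ onto the first strand of colour $\kappa$. The edge $zv$ forces $z$ onto the third or fourth. The vertices $y'$ and $z'$ lie in lanes adjacent to the strands of $y$ and $z$. So $e^*$ crosses all strands strictly between these two. There are exactly $2M+1$ of them if $z$ is on the third strand of colour $\kappa$, and more if it is on the fourth. This gives the stated word. It is attained by drawing the path vertically.
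\end{proof}

From now on we number the positions of a word from its centre, which has position $0$.

\begin{lemma}\label{lem:marker}
Let $Z\ge X$. We can build an instance with $O(d+\log Z)$ pins and edges, with budgets $O(X^2Z)$, that has a colour $\star$ and a saturated edge with the following properties. The words of its language have odd length at least $2Z+1$. In each of them, the set of positions of $\star$ within $[-Z,Z]$ equals $Q(\delta)$ for some values $\delta_j\in[\delta_j^-,\delta_j^+]$ of the generators of $\A$. Every such $\delta$ occurs.
\end{lemma}
\begin{proof}
Start with two parallel edges $uv$ of budgets $0$ and $1$. Put one pin in each of the two faces, give both the same colour, and join each to $u$ by an edge of budget $0$. The edge of budget $1$ is saturated, and its language is a single letter. Apply \textsf{Fold} $\lceil\log_2(Z+1)\rceil$ times, and let $\star$ be the last new colour. The word now has length at least $2Z+1$, and $\star$ occurs only at position $0$.

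We add the generators in the order $j=0,\dots,d-1$. Suppose that the current words have length $N=2c+1$. Suppose also that within $[-Z,Z]$ they have $\star$ exactly on $Q_j=\{\sum_{i<j}\pm\delta_i\}$, where $Q_0=\{0\}$. Apply $\textsf{Insert}(c+\delta_j^-,c+\delta_j^+)$. This gives words $A\kappa B$ in which $A$ ends at the old position $\delta_j-1$, for an arbitrary $\delta_j\in[\delta_j^-,\delta_j^+]$. Two applications of \textsf{Fold} give
\[ A\,\kappa\,B\,\kappa_1\,\rev B\,\kappa\,\rev A\;\kappa_2\;A\,\kappa\,B\,\kappa_1\,\rev B\,\kappa\,\rev A .\]
Now $\textsf{Cut}(\kappa)$ applies with $M=N+1$. It gives $B\kappa_1\rev B\kappa\rev A\kappa_2A$, a word of fixed length that ends in $A$. One more \textsf{Fold} gives a word of length $4N+7$ with $A\kappa_3\rev A$ at its centre.

The new positions $[-Z,-1]$ carry the letters of the old positions $[\delta_j-Z,\delta_j-1]$. This interval lies in $[-Z,Z]$. It contains $Q_j$, because $\sum_{i<j}\delta_i<\delta_j$ and $\sum_{i\le j}\delta_i\le Z$. So within $[-Z,Z]$ the new word has $\star$ exactly on $(Q_j-\delta_j)\cup(\delta_j-Q_j)$. This set is $Q_{j+1}$, since $Q_j=-Q_j$.

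The final length is $O(4^dZ)$. By induction $\delta_j^+\ge2^j$, so $2^d\le X+1$, and the bound on the budgets follows.
\end{proof}

\subsubsection{The spiral gadget}\label{sec:spiral}

\begin{definition}\textbf{(spirals)}\label{def:spiral}
A \emph{spiral} with $R\ge1$ \emph{links} has four pins $y,f_0,f_R,z$ of distinct old colours, and uncoloured vertices $f_1,\dots,f_{R-1}$. We specify its rotation system by a \emph{standard picture} (Figure~\ref{fig:spiral}). Put $y=(0,a)$, $z=(0,b)$ and $f_i=(i+1,\eta_i)$, where $a<\eta_i<b$. Link $i$ consists of two edges from $f_{i-1}$ to $f_i$:
\begin{itemize}
\item the \emph{short} edge $s_i$ is a straight segment;
\item the \emph{long} edge $\ell_i$ goes down to height $a-\frac{i}{R+1}$, left to abscissa $-i$, up to height $b+\frac{i}{R+1}$, right to abscissa $i+1$, and down to $f_i$.
\end{itemize}
There are three more straight edges, each of budget $N$: the edge $yz$, the edge $yf_0$, and an edge going up and to the right from $f_R$ to $v$.

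The \emph{length} of an edge in a drawing is its number of crossings with strands, plus $\frac12$ for each end that is a pin. The parameters of link $i$ are upper bounds $\alpha_i$ and $\beta_i$ on the lengths of $s_i$ and $\ell_i$. Formally, if $\pi_i$ of the vertices $f_{i-1},f_i$ are pins, then the two budgets are $\alpha_i-\pi_i/2$ and $\beta_i-\pi_i/2$. These must be non-negative integers.
\end{definition}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1,yscale=0.6]
\foreach \j in {0,...,8} \draw[gray!50] (-4,\j)--(5.5,\j);
\draw[blue,thick] (1,3)--(1,0.75)--(-1,0.75)--(-1,7.25)--(2,7.25)--(2,0.5)--(-2,0.5)--(-2,7.5)--(3,7.5)--(3,0.25)--(-3,0.25)--(-3,7.75)--(4,7.75)--(4,5);
\draw[red,very thick] (1,3)--(2,3.5)--(3,4.5)--(4,5);
\draw (0,7)--(0,1)--(1,3); \draw (4,5)--(5,8.7) node[above]{to $v$};
\foreach \p/\q in {0/1,0/7,1/3,4/5} \node[circle,fill,inner sep=1.8pt] at (\p,\q) {};
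\foreach \p/\q in {2/3.5,3/4.5} \node[circle,draw,fill=white,inner sep=1.5pt] at (\p,\q) {};
\node[above left] at (0,1) {$y$}; \node[below left] at (0,7) {$z$};
\node[above] at (1,3) {$f_0$}; \node[below right] at (4,5) {$f_3$};
\foreach \j/\t in {1/a,3/p,5/q,7/b} \node[left] at (-4,\j) {$\t$};
\end{tikzpicture}
\caption{A spiral with three links. Strands are grey, short edges are red and long edges are blue. Only the four black vertices are pins.\label{fig:spiral}}
\end{figure}

\begin{lemma}\label{lem:spiral}
Consider drawings of a spiral in which $y,f_0,f_R,z$ lie on given strands $a,p,q,b$ of their respective colours. Assume that $a+\sum_i\alpha_i<q<b-\sum_i\alpha_i$, and put $m=2(b-a+1)$.
\begin{enumerate}
\item[(i)] If such a drawing exists, then there are real numbers $\Delta_i$ with $|\sum_i\Delta_i|=|q-p|$ and
\begin{equation}\label{eq:links}
|\Delta_i|\le\alpha_i,\qquad|m-\Delta_i|\le\beta_i\qquad(1\le i\le R).
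\end{equation}
\item[(ii)] If numbers $\Delta_i\in\alpha_i+\mathbb Z$ satisfy~\eqref{eq:links} and $\sum_i\Delta_i=q-p$, then such a drawing exists.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $K$ be the edge $yz$, and let $U$ be the part of the rectangle strictly between strands $a$ and $b$. The path $s_1\cdots s_R$ ends on strand $q$ and has length at most $\sum_i\alpha_i$. By the assumption on $q$, it lies in $U$.

We define a sign $\sigma$ that records on which side of $K$ a point lies. The set $K\cap U$ consists of finitely many arcs with ends on the strands $a$ and $b$, and each of them cuts $U$ in two. Give signs to the components of $U\setminus K$ so that the sign changes across each arc and equals $-1$ along $e$. Since $K$ runs from strand $a$ to strand $b$, an odd number of the arcs join these two strands. So $\sigma=+1$ along $e'$. On strand $a$, put $\sigma=-1$ to the left of $y$ and $\sigma=+1$ to its right. Do the same on strand $b$ with $z$. Then along each strand $j\in[a,b]$, the sign starts at $-1$, ends at $+1$, and changes only at points of $K$.

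Direct $s_i$ and $\ell_i$ from $f_{i-1}$ to $f_i$. For such an edge $\gamma$, let $\theta(\gamma)$ be a sum over its crossings with the strands $a,\dots,b$. An upward crossing at a point $w$ contributes $\sigma(w)$, and a downward crossing contributes $-\sigma(w)$. An end of $\gamma$ at a pin contributes in the same way, with weight $\frac12$. Clearly $|\theta(\gamma)|$ is at most the length of $\gamma$.

Let $C_i$ be $s_i$ followed by the reverse of $\ell_i$. The rotation system is that of the standard picture, so $C_i$ is a counterclockwise simple closed curve with $K$ in its interior. Follow a strand $j\in[a,b]$ from left to right. It enters the interior of $C_i$ where $C_i$ goes down, and leaves where $C_i$ goes up. (At a pin, the two half contributions add up if $C_i$ crosses the strand, and cancel if it only touches it.) Hence strand $j$ contributes to $\theta(s_i)-\theta(\ell_i)$ the total change of $\sigma$ over its pieces inside $C_i$. All changes of $\sigma$ on the strand happen inside $C_i$, so this contribution is $2$. Summing over $j$ gives
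\[\theta(s_i)-\theta(\ell_i)=m.\]
Thus the numbers $\Delta_i=\theta(s_i)$ satisfy~\eqref{eq:links}. The path $s_1\cdots s_R$ lies in $U\setminus K$, so $\sigma$ is constant on it. Therefore $\sum_i\Delta_i=\pm(q-p)$.

(ii) Use the standard picture with $\eta_i=p+\Delta_1+\dots+\Delta_i$. We have $|\eta_i-q|\le\sum_j\alpha_j$, so $a<\eta_i<b$. If $R\ge2$, then $\Delta_1,\Delta_R\in\frac12+\mathbb Z$ and the other $\Delta_i$ are integers. So the uncoloured vertices avoid the strands. The length of $s_i$ is $|\Delta_i|\le\alpha_i$. The length of $\ell_i$ is
\[(\eta_{i-1}-a+\tfrac12)+(b-a+1)+(b+\tfrac12-\eta_i)=m-\Delta_i\le\beta_i.\]
Each of the other three edges crosses every strand at most once.
\end{proof}

\subsubsection{Obtaining the instance $H$ from $\A$}\label{sec:assemble}

Recall that $\A$ has size $s$ and magnitude $X$. Put $\Gamma=20X^2$. We build $H$ in four steps.

\begin{enumerate}
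\item \textbf{Copies and offsets.} For each constraint (C), create private copies of its four variables, with the same intervals. Give every variable $x$, including the copies, an \emph{offset} $o(x)$. The offsets are distinct positive multiples of $\Gamma$. The copies of $v_1,v_2,v_3,v_4$ in one constraint get offsets of the form $o,\ o+\Gamma,\ o+2\Gamma,\ o+4\Gamma$. We can arrange that the largest offset $P$ is $O(s\Gamma)$.

\item \textbf{One strand for each variable.} Apply Lemma~\ref{lem:marker} with $Z=4P$. We keep numbering positions from the letter that is the centre at this moment. For each variable $x$, in increasing order of offsets, use \textsf{Insert} to add a new colour, also called $x$. We allow it exactly the positions $o(x)+\xi$ with $\xi$ in the interval of $x$, and we call $\xi$ the \emph{value} of $x$ in the word. Then insert two \emph{guard} colours at the positions $-3P$ and $3P$. Open a last corridor along the resulting saturated edge. The spirals of the next two steps are placed in it side by side.

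\item \textbf{Distance tests.} A \emph{distance test} for two colours and a number $g\in[1,P]$ is a spiral with one link. Its pins $y,z$ have the lower and upper guard colours, and $f_0,f_1$ have the two given colours. Its parameters are $\alpha_1=g$ and $\beta_1=2(6P+1)-g$. For each copy $x'$ of a variable $x$, add a distance test for $x,x'$ with $g=|o(x)-o(x')|$. For each constraint $x\in Q(\delta)$, add a distance test for $\star,x$ with $g=o(x)$, in which $f_1$ has colour $x$.

\item \textbf{Convex tests.} Consider a constraint $v_3-v_2\ge2\varphi(v_4-v_1)$. The first differences of $\varphi$ form a non-decreasing sequence in $[1,2X]$. So on its domain we can write
\[ 2\varphi(t)=c+2t+\sum_{i=2}^{R-1}2(t-t_i)_+ \]
with $2\le R\le 2X+2$, integers $|t_i|\le X$ (repetitions allowed) and an integer $|c|\le4X$. Add a spiral with $R$ links whose pins $y,f_0,f_R,z$ have the colours of the copies of $v_1,v_2,v_3,v_4$. Put $m_0=8\Gamma+2$ and $c_1=\Gamma+c+2X(R-2)+\frac12$. The parameters are
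\[
(\alpha_i,\beta_i)=\begin{cases}
(\Gamma+10X^2+\frac12,\ \ m_0-c_1)&\text{if }i=1,\\
(2X,\ \ m_0+2t_i+2X)&\text{if }1<i<R,\\
(\frac12,\ \ m_0+2X+\frac12)&\text{if }i=R.
\end{cases}
\]
\end{enumerate}

This completes the construction. The instance $H$ has $O(s+\log X)=O(h)$ pins, each of degree at most $3$. Its number of edges and its budgets are $\poly(s,X)=2^{O(h)}$, and it can be built in $2^{O(h)}$ time.

Let $\Lang^*$ be the language of the edge along which the last corridor is opened. Every insertion in Step~2 takes place outside $[-X,X]$, and farther from the centre than all earlier insertions of that step on the same side. It moves only letters that are still farther out, and it moves them outwards. So Lemmas~\ref{lem:ops} and~\ref{lem:marker} give the following.

\begin{claim}\label{clm:words}
In each word of $\Lang^*$, every variable colour and guard colour occurs exactly once, at a position allowed in Step~2. Within $[-3P,3P]$, the colour $\star$ occurs exactly on $Q(\delta)\subseteq[-X,X]$ for some values $\delta$ of the generators. Every choice of values for the variables, copies and generators, within their intervals, occurs in some word.\qed
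\end{claim}

\begin{claim}\label{clm:tests}
Fix a word of $\Lang^*$.
\begin{enumerate}
\item[(a)] A distance test has a drawing if and only if its two colours occur at positions $p,q$ with $|q-p|=g$.
\item[(b)] A convex test has a drawing if and only if the values of its four copies satisfy $v_3-v_2\ge2\varphi(v_4-v_1)$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) Here $a=-3P$, $b=3P$, $\alpha_1\le P$ and $0<q<2P$, so Lemma~\ref{lem:spiral} applies. We have $\beta_1=m-g$, so~\eqref{eq:links} holds exactly for $\Delta_1=g$.

(b) Put $t=v_4-v_1$, so that $|t|\le X$. The offsets give $m=m_0+2t$ and $q-p=\Gamma+v_3-v_2>0$. Both $q-a$ and $b-q$ are at least $2\Gamma-2X$, while $\sum_i\alpha_i\le\Gamma+15X^2<2\Gamma-2X$. So Lemma~\ref{lem:spiral} applies.

Since $\alpha_i<m$, condition~\eqref{eq:links} says that $\lambda_i\le\Delta_i\le\alpha_i$, where $\lambda_i=\max(-\alpha_i,m-\beta_i)$. Substituting the parameters gives
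\[
\lambda_1=2t+c_1,\qquad\lambda_i=2(t-t_i)_+-2X\quad(1<i<R),\qquad\lambda_R=-\tfrac12 .
\]
Each $\alpha_i-\lambda_i$ is a non-negative integer. Moreover,
\[\sum_i\lambda_i=\Gamma+2\varphi(t)\qquad\text{and}\qquad\sum_i\alpha_i\ge\Gamma+10X^2\ge q-p.\]
If a drawing exists, then Lemma~\ref{lem:spiral}(i) gives $q-p\ge\sum_i\lambda_i$, which is the stated inequality. Conversely, suppose that $q-p\ge\sum_i\lambda_i$. Start from $\Delta_i=\lambda_i$ and raise these numbers in unit steps, never above $\alpha_i$, until they sum to $q-p$. Then Lemma~\ref{lem:spiral}(ii) gives a drawing.
\end{proof}

\subsection{Solution for \curve $\Rightarrow$ Solution for \mt}\label{sec:sound}

\begin{lemma}\label{lem:sound}
If $H$ has a routing, then the instance of \mt has a solution.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:corridor}, the routing gives a drawing of all the tests over one word of $\Lang^*$. Read the values of the variables, copies and generators from this word, using Claim~\ref{clm:words}. We check that they solve $\A$.

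Let $x'$ be a copy of $x$. Their two letters appear in the order of their offsets. By Claim~\ref{clm:tests}(a), they are at distance $|o(x)-o(x')|$. So $x$ and $x'$ have the same value. By Claim~\ref{clm:tests}(b), all constraints (C) hold.

Consider a constraint $x\in Q(\delta)$, and let $\xi$ be the value of $x$. By Claim~\ref{clm:tests}(a), the colour $\star$ occurs at position $\xi$ or at position $2o(x)+\xi$. The second position lies in $(X,3P]$, where $\star$ does not occur. Hence $\xi\in Q(\delta)$.

So $\A$ has a solution, and (A1)--(A3) hold. By (A2), we have $z_i\ge x_i^2+x_i$ for every $i$, with strict inequality if $x_i\notin\mathcal R_i$. By~\eqref{eq:squares}, all these inequalities are equalities. So $x_i\in\mathcal R_i$ for all $i$. In the same way, $y_j\in\mathcal C_j$ for all $j$. Together with (A1), this is a solution of \mt.
\end{proof}

\subsection{Solution for \mt $\Rightarrow$ Solution for \curve}\label{sec:complete}

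\begin{lemma}\label{lem:complete}
If the instance of \mt has a solution, then $H$ has a routing.
\end{lemma}
\begin{proof}
Given a solution $(x_i),(y_j)$, put $z_i=x_i^2+x_i$ and $z'_j=y_j^2+y_j$. Then (A1), (A2) and~\eqref{eq:squares} hold, so these values extend to a solution of $\A$. Give each copy the value of its original. By Claim~\ref{clm:words}, some word $W\in\Lang^*$ has these values of the variables, copies and generators.

In $W$, each copy $x'$ is at distance $|o(x)-o(x')|$ from its original $x$. For each constraint $x\in Q(\delta)$, there is a letter $\star$ at distance $o(x)$ from the letter $x$. All constraints (C) hold for the copies. So by Claim~\ref{clm:tests}, every test has a drawing over $W$, and we may take it to be a standard picture. Shrink these pictures horizontally and place them side by side in the prescribed order. They meet only at $v$, so together they form a drawing of the whole gadget. By Lemma~\ref{lem:corridor}, $H$ has a routing.
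\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to replace curves by paths.

\begin{lemma}\label{lem:graph}
Consider an instance of \curve with $\rho$ pins, each of degree at most $3$. Let $T$ be its number of edges plus the sum of its budgets. We can build at most $\rho!\cdot12^\rho$ instances of \vdp, each in $\poly(T)$ time, such that a routing exists if and only if one of them has a solution. Each has fewer than $\rho$ terminal pairs, and its graph is planar with $\poly(T)$ vertices and maximum degree at most $3$. Its terminals are distinct and have degree $1$.
\end{lemma}
\begin{proof}
A \emph{corner} of a pin is an angle between two consecutive edges at it, so a pin has at most three corners. Guess the order in which each curve visits its pins. At each pin, guess the corners through which the curve arrives and leaves, and their order if the corners coincide. There are at most $\rho!\cdot12^\rho$ guesses. We build one graph for each guess.

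Put $c(e)$ \emph{ports} on each edge $e$. For each guessed arrival or departure, put a port in the corresponding corner. The terminal pairs consist of the departure port of a pin and the arrival port of the next pin of the same colour.

Every face is an open disc, because the plane graph is connected. Number the ports along its boundary walk as $1,\dots,r$, where a port on an edge is counted once for each side of the edge. Draw an $r\times r$ grid in the face, and attach port $i$ from below to the bottom vertex of column $i$. Finally, apply the splitting operation of~\cite{Chi,CFS} to every grid vertex: replace it by two adjacent vertices, one taking its west and south edges and the other its east and north edges. The ports and split grids form a plane graph with the stated size and degrees.

Suppose that a routing agrees with the guess. Slide its crossings along the edges onto distinct ports, keeping their order. In each face, the pieces of the curves form a non-crossing partial matching of the ports. Join matched ports $i<j$ through column $i$, row $j-i$ and column $j$. These routes are vertex-disjoint, since a pair nested inside another uses a lower row. They remain vertex-disjoint after splitting. Together they join all terminal pairs.

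Conversely, vertex-disjoint paths in this plane graph are disjoint simple curves. They avoid the vertices of the given instance, and they meet an edge $e$ only by crossing it at one of its $c(e)$ ports. Extend them inside the corners to the pins. This gives a routing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a sparse formula with $\nu$ variables. Lemma~\ref{lem:sat} gives an equivalent instance of \mt with $h=O(\sqrt\nu)$. From it we build $H$ as in Section~\ref{sec:construction}. By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, $H$ has a routing if and only if the formula is satisfiable.

Apply Lemma~\ref{lem:graph} with $\rho=O(h)$ and $T=2^{O(h)}$. In $2^{O(h\log h)}$ time we obtain $2^{O(h\log h)}$ planar instances of maximum degree at most $3$, each with $k=O(h)$ and $n=2^{O(h)}$. The formula is satisfiable if and only if one of them has a solution. A $2^{o(k^2)}\cdot n^{o(k)}$ time algorithm for \vdp would therefore decide the formula in time
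\[ 2^{O(h\log h)}\cdot2^{o(h^2)}\cdot\big(2^{O(h)}\big)^{o(h)}=2^{o(\nu)},\]
which contradicts ETH.

In these instances the terminals are distinct and have degree $1$. So two edge-disjoint solution paths could share a vertex only if it had degree at least $4$. Hence \edp has the same answers on them, and the same lower bound follows.
\end{proof}

\section{Conclusion \& Open Questions}\label{sec:conclusion}

Under ETH, the optimal parameter dependence of \vdp on undirected planar graphs is $2^{\Theta(k^2)}$, even for maximum degree $3$. This answers the question of W{\l}odarczyk and Zehavi~\cite{WZ}, and it shows that the algorithms of Schrijver~\cite{Sch} and Lokshtanov et al.~\cite{LMPSZ} are optimal up to constants in their exponents. Our work leaves the following questions open:
\begin{itemize}
\item On directed planar graphs, the dependence on $k$ for \vdp now lies between $2^{\Omega(k^2)}$ and $2^{2^{O(k^2)}}$~\cite{CMPP}. Can edge directions force corridors with $2^{\omega(k)}$ strands, and so give a stronger lower bound?
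\item Is the lower bound also tight for \edp on undirected planar graphs of arbitrary degree? Paths may cross in that setting, and our reduction makes no use of this.
\item Our graphs have exponentially many vertices. Is there a polynomial-time reduction from sparse formulas with $\nu$ variables to planar instances with $O(\sqrt\nu)$ terminal pairs?
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem{AKKLST} I. Adler, S. G. Kolliopoulos, P. K. Krause, D. Lokshtanov, S. Saurabh and D. M. Thilikos. Irrelevant vertices for the planar disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 122:815--843, 2017.
\bibitem{AK} I. Adler and P. K. Krause. A lower bound on the tree-width of graphs with irrelevant vertices. \emph{J. Combin. Theory Ser. B}, 2019. arXiv:1901.04325.
\bibitem{BS} J. Baste and I. Sau. The role of planarity in connectivity problems parameterized by treewidth. \emph{Theoret. Comput. Sci.}, 2015. arXiv:1312.2889.
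\bibitem{CGKTW} D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos and S. Wiederrecht. Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902, 2026.
\bibitem{Chi} R. Chitnis. A tight lower bound for edge-disjoint paths on planar DAGs. \emph{CIAC}, 2021. arXiv:2101.10742.
\bibitem{CFS} R. Chitnis, A. E. Feldmann and O. Such\'y. A tight lower bound for planar Steiner orientation. \emph{Algorithmica}, 2019.
\bibitem{COO} K. Cho, E. Oh and S. Oh. Parameterized algorithm for the disjoint path problem on planar graphs: exponential in $k^2$ and linear in $n$. \emph{SODA}, 2023. arXiv:2211.03341.
\bibitem{COW} K. Cho, E. Oh and S. Wiederrecht. Linear-time FPT algorithm for surface disjoint paths via surface cutting. arXiv:2609.29324, 2026.
\bibitem{CMPP} M. Cygan, D. Marx, M. Pilipczuk and M. Pilipczuk. The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable. \emph{FOCS}, 2013.
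\bibitem{IPZ} R. Impagliazzo, R. Paturi and F. Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.}, 63(4):512--530, 2001.
\bibitem{KPS} T. Korhonen, M. Pilipczuk and G. Stamoulis. Minor containment and disjoint paths in almost-linear time. \emph{FOCS}, 2024.
\bibitem{LMS} D. Lokshtanov, D. Marx and S. Saurabh. Slightly superexponential parameterized problems. \emph{SIAM J. Comput.}, 2018.
\bibitem{LMPSZ} D. Lokshtanov, P. Misra, M. Pilipczuk, S. Saurabh and M. Zehavi. An exponential time parameterized algorithm for planar disjoint paths. \emph{STOC}, 2020. arXiv:2103.17041.
\bibitem{Lynch} J. F. Lynch. The equivalence of theorem proving and the interconnection problem. \emph{ACM SIGDA Newsletter}, 1975.
\bibitem{MS} D. Marx and A. Sidiropoulos. The limited blessing of low dimensionality: when $1-1/d$ is the best possible exponent for $d$-dimensional geometric problems. \emph{SoCG}, 2014.
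\bibitem{NC} M. A. Nielsen and I. L. Chuang. \emph{Quantum Computation and Quantum Information}. Cambridge University Press, 2000.
\bibitem{PSW} M. Pilipczuk, G. Stamoulis and M. W{\l}odarczyk. Planar disjoint shortest paths is fixed-parameter tractable. arXiv:2505.03353, 2025.
\bibitem{RS} N. Robertson and P. D. Seymour. Graph minors XIII: the disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 63(1):65--110, 1995.
\bibitem{Sch} A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. \emph{SIAM J. Comput.}, 23(4):780--788, 1994.
\bibitem{WZ} M. W{\l}odarczyk and M. Zehavi. Planar disjoint paths, treewidth, and kernels. \emph{FOCS}, 2023. arXiv:2307.06792.
\end{thebibliography}

\end{document}
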